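# A Universal Open Cork for Simply Connected 4-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smooth structures on simply connected 4-manifolds are studied by cutting out an exotic $\mathbb R^4$ and regluing it along its end. A single exotic $\mathbb R^4$ is constructed that embeds in every closed, simply connected 4-manifold $X$ so that its regluings are precisely the smooth manifolds homeomorphic to $X$. No compact contractible manifold has this property, even when $X$ is fixed to be the $K3$ surface. The exotic $\mathbb R^4$ is realized as a domain of holomorphy in $\mathbb C^2$. Any finite list of smoothings of $X$ is obtained from the powers of one gluing map.

## 0. Introduction

The difference between two smoothings of a simply connected 4-manifold can always be confined to a contractible region. The oldest result of this kind uses an open region. Suppose that $R\subset X$ is an open subset homeomorphic to $\mathbb R^4$, and that $f$ is a diffeomorphism of the end of $R$. We can remove a large compact part of $R$ and glue $R$ back in by $f$. The resulting smooth manifold $X_f$ is homeomorphic to $X$. The work of Casson [C] and Freedman [F] on h-cobordisms gives a converse (see also [DF], [G4]).

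**Theorem 0.1** (Casson, Freedman). *If $X$ and $X'$ are homeomorphic closed, simply connected smooth 4-manifolds, then $X'$ is diffeomorphic to $X_f$ for some open $R\subset X$ homeomorphic to $\mathbb R^4$ and some diffeomorphism $f$ of its end.*

The same holds with $R$ replaced by a compact contractible submanifold, or *cork*, by Curtis, Freedman, Hsiang and Stong [CFHS] and Matveyev [M]. Akbulut and Matveyev [AM] showed that the cork can be taken to be Stein. In all of these theorems, the region depends on both $X$ and $X'$. One would like to know whether a single region can produce every smoothing of $X$, and whether that region can even be independent of $X$.

For compact regions the answer is negative. One cork can produce infinitely many smoothings (Gompf [G3]), or any prescribed finite list of them (Melvin and Schwartz [MS]). However, Tange [T] showed that no fixed cork produces all smoothings in general, and Yasui [Y] extended this to a much wider class of compact submanifolds.

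For open regions the question has, to our knowledge, remained unanswered. Gompf [G4] studied how far a closed manifold can be changed by regluing an exotic $\mathbb R^4$. He showed that for a broad class of examples, such regluings and cork twists are interchangeable up to blowups. We also recall that a preliminary version of [MS] announced infinite and universal cork theorems for noncompact corks with boundary. These do not appear in the final version, and we do not use them.

In the present article we answer both parts of the question affirmatively. We construct an exotic $\mathbb R^4$, denoted $R$, with the following property (Theorem 4.1). *Every closed, simply connected smooth 4-manifold $X$ contains a copy of $R$ for which the manifolds $X_f$ are exactly the smooth manifolds homeomorphic to $X$.* The embedding is fixed once $X$ is given, and only the gluing map varies. There is a corresponding statement for manifolds with boundary. For the same embedding, any finite list of smoothings is realized by powers of a single $f$ (Corollary 4.3). Furthermore, $R$ is diffeomorphic to a bounded domain of holomorphy in $\mathbb C^2$, and if $X$ is a complex surface then $R$ can be embedded in it as a Stein open subset (Corollary 4.4).

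The main step is to localize infinitely many h-cobordisms of $X$ in pairwise disjoint topological balls (Theorem 3.1). For finitely many corks, a separation theorem appears in [MS]. In the infinite case, the regions already chosen must be left intact while the next one is found. We use the fact that each of our balls lies in a *smooth* ball after stabilization by $S^2\times S^2$. The middle level of the next h-cobordism is such a stabilization, so its attaching spheres can be pushed off all of the earlier regions.

The other ingredient is that the exotic $\mathbb R^4$ coming from any h-cobordism can be chosen to be Stein (Section 2). For the simplest such $\mathbb R^4$ this is due to Gompf [G1]. We obtain $R$ as an infinite end sum of these Stein pieces, as in [G4], using Matveyev's doubling trick [M] to produce the gluing maps.

Our gluing map depends on the smoothing to be produced. We make no claim about the different problem of finding one compact cork and one gluing map that relate all exotic pairs as the embedding varies.

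## 1. Casson handles and h-cobordisms

In this section we fix terminology and collect the known results that we need. Manifolds are smooth and oriented unless otherwise stated. Homeomorphisms, diffeomorphisms and codimension-0 embeddings preserve orientation.

An *end diffeomorphism* of an open 4-manifold $R$ is a diffeomorphism $f:R-\operatorname{int}K\to R-\operatorname{int}K'$, where $K$ and $K'$ are compact codimension-0 submanifolds. For an embedding $R\subset X$, set
$$X_f=(X-\operatorname{int}K)\cup_{f|\partial K}K'.$$
This is unchanged when $K$ is enlarged, and it depends on the embedding only through the isotopy class of its restriction to $K$. The manifold $X_f$ contains a new copy of $R$, and $X_{g\circ f}=(X_f)_g$. If $R$ is homeomorphic to $\mathbb R^4$, then $X_f$ is homeomorphic to $X$ by the topological Schoenflies Theorem [G4, §2].

A *kinky handle* is a 2-handle with $k_+$ positive and $k_-$ negative self-plumbings. Its attaching circle is framed by the usual convention, which corrects the normal framing of the immersed core by $2(k_+-k_-)$. Attaching kinky handles in successive layers produces *Casson towers* $T^1\subset T^2\subset\cdots$. Their union, with all boundary removed except the open attaching region, is a *Casson handle*. We use the following facts, in which all maps preserve the framed attaching circle.

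**(C1)** If ordinary 2-handles are attached to $T^\ell$ in place of the next layer, the result is a standard 2-handle. Every Casson handle embeds in the standard 2-handle [C].

**(C2)** Every Casson handle is homeomorphic to $D^2\times\mathbb R^2$, and every tower $T^6$ contains a Casson handle [F].

**(C3)** Every Casson handle contains another, obtained by adding positive self-plumbings, in which the first stage has $k_+-k_-$ as large as desired and all other kinky handles have $k_+>k_-$ [G1, §3].

Call a possibly infinite handlebody *admissible* if its handles have index at most 2, and each 2-handle is attached along a Legendrian knot in the boundary of the 0- and 1-handles, with framing one less than the contact framing. The first assertion below is due to Eliashberg [E]; see [G1, Theorem 1.3]. The second is from [G1, §3].

**Theorem 1.1** (Eliashberg, Gompf). *The interior of an admissible handlebody admits a Stein structure. Suppose that a Casson handle is attached to an admissible handlebody along a Legendrian knot in the boundary of the 0- and 1-handles, with framing exceeding the contact framing by $m$. If its first stage satisfies $2(k_+-k_-)>m$ and its other kinky handles satisfy $k_+>k_-$, then the union is again given by an admissible handlebody.*

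We now describe the configuration that appears in the middle level of an h-cobordism.

**Definition 1.2.** A *sphere pair* in a 4-manifold consists of two transverse families $S=S_1\sqcup\dots\sqcup S_k$ and $S'=S'_1\sqcup\dots\sqcup S'_k$ of embedded 2-spheres with trivial normal bundles, such that $S_i\cdot S'_j=\delta_{ij}$. We write $N$ for a regular neighborhood of $S\cup S'$. We write $E$ and $E'$ for the manifolds obtained from $N$ by surgery on $S$ and on $S'$, respectively. Thus $\partial E=\partial N=\partial E'$.

**Theorem 1.3** (Casson). *Let $(S,S')$ be a sphere pair in a 4-manifold $M$, not necessarily compact, such that $M$, $M-S$ and $M-S'$ are simply connected. After an isotopy of $S'$, there is a framed link $L\subset\partial N$ for which the following hold.*

*(a) $N$ is connected, and each sphere contains at least two points of $S\cap S'$.*

*(b) Attaching 2-handles along $L$ to either $E$ or $E'$ yields $B^4$.*

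*(c) There are disjoint Casson handles in $M-\operatorname{int}N$ attached along $L$.*

*Proof.* This is the argument of [C, Lecture III]; see also [DF] and [GS, §9.3]. Since it is usually presented for closed $M$, we recall it.

The group $\pi_1(M-S-S')$ is perfect, because $S_i\cdot S'_j=\delta_{ij}$. It is normally generated by the $k$ meridians of $S$, and also by those of $S'$. Hence it is normally generated by finitely many commutators of a meridian of $S$ with a meridian of $S'$. Each of these is killed by a finger move of $S'$ through $S$. Further finger moves achieve (a), and $M-\operatorname{int}N$ remains simply connected.

Group the excess intersections into cancelling pairs. Choose disjoint Whitney circles for them in $\partial N$, with null-homotopies in $M-\operatorname{int}N$. We can assume that each null-homotopy induces the Whitney framing modulo 2. Indeed, twisting the circle once around the adjacent sphere $S_i$ changes the parity, since $S_i'$ has even square.

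If 2-handles are attached to the Whitney circles, the Whitney trick identifies the result with a punctured $\#k\,S^2\times S^2$ together with some 1-handles. In this manifold, $S$ and $S'$ are isotopic to the two families of factors. Let $L$ consist of the Whitney circles together with circles cancelling these 1-handles. Then (b) holds for any framings on the added circles.

The link $L$ is a basis for $H_1(\partial N)$. The dual basis of $H_2(\partial N)$ supplies algebraic duals of square zero for null-homotopies of the components of $L$. By adding these duals, we make the null-homotopies algebraically disjoint and correct the Whitney framings. Now Casson's Embedding Theorem [C, Lecture I] gives (c). Each stage of its proof takes place in a compact subset, so it does not require $M$ to be compact. ∎

## 2. Stein blocks

In this section we show that the pieces provided by Theorem 1.3 can be made Stein. We describe them by compact data, so that only countably many occur.

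**Definition 2.1.** A *block* is a triple $(N,L,T)$. Here $N$ is the neighborhood of a sphere pair, $L\subset\partial N$ is a framed link, conditions (a) and (b) of Theorem 1.3 hold, and $T$ is a family of 6-stage Casson towers attached along $L$.

There are countably many blocks up to diffeomorphism.

**Proposition 2.2.** *For each block there is a family $CH\subset T$ of Casson handles attached along $L$ such that both $E\cup CH$ and $E'\cup CH$ are given by admissible handlebodies.*

*Proof.* We first show that $E$ is an admissible handlebody. The manifold $N$ is a plumbing of the products $S_i\times D^2$ and $S'_j\times D^2$. Surgery on $S$ replaces each $S_i\times D^2$ by $D^3\times S^1$. What remains of $S'_j\times D^2$ is $F_j\times D^2$, where $F_j$ is a sphere with $d_j\ge2$ holes, one for each intersection point. Thus $E$ is obtained from $k$ copies of $D^3\times S^1$ by attaching the products $F_j\times D^2$ along $\partial F_j\times D^2$. Each circle of $\partial F_j$ is glued, with the product framing, to a circle $\{p\}\times S^1$ with $p\in\partial D^3$.

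In the standard Legendrian diagram of $D^3\times S^1$ [G1, §2], the circles $\{p\}\times S^1$ are parallel horizontal strands running over the 1-handle. They have no cusps or crossings, so their contact framings are the product framings.

The product $F_j\times D^2$ consists of $d_j-1$ one-handles and a single 2-handle. The 2-handle is attached along the connected sum of the $d_j$ oriented circles, formed across these 1-handles, and its framing is the sum of their product framings. Attach the 1-handles as Stein handles and form the Legendrian connected sum. Each connected sum makes the contact framing one greater than the sum of the contact framings of the summands. (This is the local computation underlying the formula $tb(K\#K')=tb(K)+tb(K')+1$; see [EH].) The contact framing of the attaching circle therefore exceeds the framing of the 2-handle by $d_j-1\ge1$. Adding $d_j-2$ zig-zags makes the difference exactly 1, so $E$ is admissible. The same argument applies to $E'$.

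Now isotope $L$ off the 2-handles of $E$ and make it Legendrian, and do the same for $E'$. By (C2), each tower of $T$ contains a Casson handle. By (C3), we can refine these Casson handles until the conditions of Theorem 1.1 hold for both Legendrian realizations of $L$. ∎

We fix one such family $CH$ for each block. By (b), (C1) and (C2), each of $E\cup CH$ and $E'\cup CH$ embeds in the 4-ball obtained by attaching ordinary 2-handles along $L$, and has interior homeomorphic to $\mathbb R^4$.

## 3. Separating infinitely many h-cobordisms

We now show that countably many h-cobordisms of a manifold can be localized in disjoint regions. By a *flat ball* we mean the image of the closed unit ball under a topological embedding of $\mathbb R^4$. Removing finitely many disjoint flat balls from a connected 4-manifold leaves it connected and, by van Kampen's Theorem, preserves its fundamental group.

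**Theorem 3.1.** *Let $X$ be a compact, simply connected 4-manifold, and let $X_1,X_2,\dots$ be h-cobordant to $X$ rel boundary. Then there are pairwise disjoint flat balls $Z_0,Z_1,Z_2,\dots$ in $\operatorname{int}X$, with $Z_0$ smooth, and for each $n\ge1$ a block $(N_n,L_n,T_n)$ and a smooth embedding*
$$E_n\cup T_n\subset\operatorname{int}Z_n,$$
*such that replacing $E_n$ by $E'_n$ transforms $X$ into a manifold diffeomorphic to $X_n$ rel boundary.*

In general, a flat ball $Z_n$ cannot be enclosed in a smooth ball of $X$. The next lemma shows that this obstruction disappears after stabilization.

**Lemma 3.2.** *Let $E$ and $L$ satisfy Theorem 1.3(b), and let $U$ be the interior of the union of $E$ with Casson handles attached along $L$. For every compact $Z\subset U$ there is a connected sum $U\#m\,S^2\times S^2$, formed away from $Z$, in which $Z$ lies in the interior of a smooth 4-ball.*

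*Proof.* Choose $\ell$ so that $Z\subset\operatorname{int}(E\cup T^\ell)$, where $T^\ell$ denotes the first $\ell$ layers of all the Casson handles. The cores of the next layer are disjoint immersed disks. Add local double points until the signed count on each disk is zero. The normal framing of each disk is then the framing with which its kinky handle is attached.

We remove the double points by Norman's trick [N]. At each one, form the connected sum with $S^2\times S^2$ at the intersection point of its two factors, so that the two sheets are summed with the two factors. The disks become embedded. Their normal framings are unchanged, since the factors have trivial normal bundles. By (C1) and Theorem 1.3(b), the union of $E\cup T^\ell$ with neighborhoods of these disks is a 4-ball. Its interior contains $Z$ and lies in $U\#m\,S^2\times S^2$, so a slightly smaller ball is as required. ∎

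*Proof of Theorem 3.1.* We construct the balls inductively, together with open sets $U_n\supset Z_n$ such that
$$U_n\cap Z_i=\emptyset\quad\text{for } i<n. \tag{3.3}$$
For $n\ge1$, the set $U_n$ will have the form in Lemma 3.2. To begin, let $Z_0$ be a smooth ball and $U_0$ a slightly larger open ball.

Suppose that $Z_i$ and $U_i$ have been chosen for $i<n$. An h-cobordism from $X$ to $X_n$ has a handle decomposition consisting of $k$ two-handles and $k$ three-handles that cancel algebraically [GS, §9.2]. Its middle level is
$$M=X\#k\,S^2\times S^2.$$
The belt spheres $S$ of the 2-handles are factors of the $k$ summands. Together with the attaching spheres $S'$ of the 3-handles, they form a sphere pair. By isotoping the attaching circles of the 2-handles, we arrange that the sums are formed away from $Z_0\cup\dots\cup Z_{n-1}$. These balls then lie in $M-S$. By adding cancelling pairs of handles, we can make $k$ as large as we wish.

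We claim that for $k$ sufficiently large, each $Z_i$ with $i<n$ lies in a smooth ball $D_i\subset M$ that is disjoint from $Z_j$ for all $j<i$. By Lemma 3.2 and (3.3), such a ball exists in a sum $X\#m_i\,S^2\times S^2$ formed in $U_i-Z_i$. (For $i=0$, take $m_0=0$.) If $k\ge m_i$, form $k-m_i$ further sums in $U_i$ away from this ball. The $k$ summing balls used here and the $k$ summing balls defining $M$ all lie in the connected manifold
$$\operatorname{int}X-(Z_0\cup\dots\cup Z_i).$$
A compactly supported isotopy of this manifold carries the first collection to the second. It induces a diffeomorphism onto $M$ that is the identity on $Z_0\cup\dots\cup Z_i$, and the claim follows.

Next we move $S'$ off the balls $Z_i$, in the order $i=0,1,\dots,n-1$. At the $i$th step, choose a point of $\operatorname{int}D_i$ that is not on $S'$, and push radially away from it until $S'$ misses $D_i$. This isotopy is supported in a small neighborhood of $D_i$. That neighborhood misses $Z_j$ for $j<i$, so no intersections with those balls are reintroduced. After the last step and a small perturbation, $(S,S')$ is a sphere pair in
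$$M_0=\operatorname{int}M-(Z_0\cup\dots\cup Z_{n-1}).$$
Note that $S$ has not moved.

The manifolds $M-S$ and $M-S'$ are complements of circles in $X$ and $X_n$, so they are simply connected. Removing flat balls does not affect this, so $M_0$, $M_0-S$ and $M_0-S'$ are simply connected. Theorem 1.3 now provides $N_n$, $L_n$ and Casson handles inside $M_0$.

Surgery on $S$ transforms $M$ back into $X$, leaving everything outside the summands unchanged. Hence $E_n$ and its Casson handles lie in $X-(Z_0\cup\dots\cup Z_{n-1})$. Replacing $E_n$ by $E_n'$ gives the result of surgery on $S'\subset M$, which is $X_n$.

Let $U_n$ be the interior of the union of $E_n$ with these Casson handles, and let $T_n$ consist of their first six layers. Then (3.3) holds. By an ambient isotopy, push $E_n\cup T_n$ slightly into its own interior, so that it is a compact subset of $U_n$. Since $U_n$ is homeomorphic to $\mathbb R^4$, there is a flat ball $Z_n\subset U_n$ containing $E_n\cup T_n$ in its interior. This completes the induction. ∎

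## 4. The universal cork

In this section we assemble the blocks into a single manifold and prove the main theorem. For each block, with its chosen Casson handles $CH$, let
$$P=(E\cup CH)\,\natural\,(E'\cup CH).$$
All boundary sums are formed with 1-handles attached to 3-balls in $\partial N$ away from $L$. The boundary of $P$ is connected. Let $P_1,P_2,\dots$ be a sequence in which the manifold $P$ of every block occurs infinitely often, and define
$$R=\operatorname{int}\,(P_1\natural P_2\natural P_3\natural\cdots),$$
where each summand is joined to the next.

**Theorem 4.1.** *The manifold $R$ is homeomorphic to $\mathbb R^4$ and admits a Stein structure. Every compact, simply connected 4-manifold $X$ admits an embedding $R\subset\operatorname{int}X$ such that each manifold h-cobordant to $X$ rel boundary is diffeomorphic rel boundary to $X_f$, for some end diffeomorphism $f$ of $R$. If $X$ is closed, the manifolds $X_f$ are precisely the smooth manifolds homeomorphic to $X$.*

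The balls of Theorem 3.1 may accumulate in a complicated way, so we need a lemma to join their contents.

**Lemma 4.2.** *Let $H_1,H_2,\dots$ be disjoint compact, connected codimension-0 submanifolds in the interior of a connected 4-manifold $X$, each built from handles of index at most 2. Then there is an injective immersion of $H_1\natural H_2\natural\cdots$ into $\operatorname{int}X$ whose restriction to each $H_1\cup\dots\cup H_n$ is ambiently isotopic to the inclusion.*

*Proof.* Suppose that $H_1,\dots,H_n$ have been joined by embedded 1-handles. By general position, we can assume that a 2-dimensional spine of $H_{n+1}$ misses the cores of these handles. Push the spine radially out of the handles, and then shrink $H_{n+1}$ toward its spine. This is achieved by an ambient isotopy fixing $H_1\cup\dots\cup H_n$. Apply it to all $H_i$ with $i>n$, leaving the 1-handles where they are.

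Now $H_{n+1}$ is disjoint from $H_1\natural\cdots\natural H_n$. The complement of their union is connected, so we can join them by the next 1-handle. Each $H_i$ is moved only finitely often, and the lemma follows. ∎

*Proof of Theorem 4.1.* By (C2), each $P_i$ is homeomorphic to a 4-ball with part of its boundary removed. Thus $R$ is homeomorphic to the interior of an infinite chain of balls, which is $\mathbb R^4$. By Proposition 2.2, $R$ is the interior of a union of admissible handlebodies joined by 1-handles. It is therefore Stein by Theorem 1.1.

Next we define the gluing maps. Shrink the copies of $E$ and $E'$ in $P_i$ along their boundary collars, so that they lie in the interior. We call these the *cores* of $P_i$. Removing their interiors from $P_i$ leaves the boundary sum of two copies of the same manifold $(\partial N\times I)\cup CH$. There is a diffeomorphism interchanging these two copies. Since $\partial P_i$ is connected, we can isotope it near $\partial P_i$ to be the identity near the 3-balls that join $P_i$ to its neighbors.

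Extend this map by the identity over the other summands. We obtain an end diffeomorphism $f_i$ of $R$ that interchanges the boundaries of the two cores of $P_i$ by the identity map of $\partial N$. For any embedding $R\subset X$, the manifold $X_{f_i}$ is therefore obtained by *exchanging the cores* of $P_i$. That is, $E$ is replaced by $E'$, and $E'$ by $E$.

Now fix $X$. Up to diffeomorphism rel boundary, only countably many manifolds are h-cobordant to $X$ rel boundary. List them as $X_1,X_2,\dots$, allowing repetitions, and apply Theorem 3.1. Choose distinct indices $i(n)$ such that $P_{i(n)}$ belongs to the block $(N_n,L_n,T_n)$. Call the remaining summands *idle*. We make the choice so that every block still has infinitely many idle summands.

We enclose each $P_i$ in a compact manifold $H_i$. For $i=i(n)$, use the inclusions $E_n\cup CH\subset E_n\cup T_n$ and $E_n'\cup CH\subset B^4$ to obtain
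$$P_i\subset H_i=(E_n\cup T_n)\,\natural\,B^4.$$
Extend the given embedding of $E_n\cup T_n$ to an embedding $H_i\subset\operatorname{int}Z_n$. For an idle summand, use $P_i\subset H_i=B^4\natural B^4$, and embed these manifolds disjointly in $Z_0$. In both cases, the 3-balls joining $P_i$ to its neighbors lie in $\partial H_i$. Lemma 4.2 now gives an embedding
$$R\subset\operatorname{int}(H_1\natural H_2\natural\cdots)\subset\operatorname{int}X.$$

Consider the effect of exchanging the cores of $P_{i(n)}$. Since $H_{i(n)}$ has only been moved by an ambient isotopy, replacing $E_n$ by $E'_n$ transforms $X$ into $X_n$. The other core $E_n'$ lies in a 4-ball, which is the union of $E'_n$ with 2-handles along $L_n$. By Theorem 1.3(b), replacing $E'_n$ by $E_n$ transforms this ball into another 4-ball. By Cerf's theorem [Ce], this does not change the diffeomorphism type. Hence $X_{f_{i(n)}}$ is diffeomorphic to $X_n$ rel boundary.

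Finally, suppose that $X$ is closed. Every smooth manifold homeomorphic to $X$ is h-cobordant to it by Wall [W], so it has the form $X_f$. Conversely, every $X_f$ is homeomorphic to $X$, as noted in Section 1. ∎

The Finite Cork Theorem of [MS] realizes any finite list of smoothings by the powers of one gluing map, using a cork that depends on the list. We can realize every such list with the same region. The proof uses the conjugation trick of Auckly, Kim, Melvin and Ruberman [AKMR]; see also [G4].

**Corollary 4.3.** *Let $R\subset X$ be the embedding constructed above, with $X$ closed. For any smooth manifolds $Y_1,\dots,Y_r$ homeomorphic to $X$, there is an end diffeomorphism $f$ of $R$ such that $X_{f^j}$ is diffeomorphic to $Y_j$ for $1\le j\le r$.*

*Proof.* We may assume that each diffeomorphism type occurs infinitely often in the list $X_1,X_2,\dots$ used above. Choose distinct summands $Q_1,\dots,Q_r$ such that exchanging the cores of $Q_j$ produces $Y_j$.

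Choose disjoint $r$-tuples $\mathcal P_0,\dots,\mathcal P_r$ of summands, each of whose $m$th entry belongs to the same block as $Q_m$. For $j\ge1$, take the $j$th entry of $\mathcal P_j$ to be $Q_j$. Take all other entries to be idle. Exchanging the cores of an idle summand only replaces balls by balls. Thus, for $j\ge1$, exchanging all cores in both $\mathcal P_0$ and $\mathcal P_j$ produces $Y_j$.

A finite boundary sum of manifolds with connected boundaries is independent of the order of the summands. Hence there is a diffeomorphism $\sigma$ of $R$ carrying the cores of $\mathcal P_j$ to those of $\mathcal P_{j-1}$ by the identity maps, with indices modulo $r+1$. Let $t$ be the composite of the maps $f_i$ for the summands in $\mathcal P_0$, and set $f=t^{-1}\sigma t$. Then
$$X_{f^j}=(X_t)_{t^{-1}\sigma^j}.$$
Regluing by either $t$ or $t^{-1}$ exchanges the cores in $\mathcal P_0$, so regluing by $t^{-1}\sigma^j$ exchanges those in $\mathcal P_j$. Since $t$ is the identity on the summands of $\mathcal P_j$, the manifold $X_{f^j}$ is obtained from $X$ by making both exchanges. It is therefore $Y_j$. ∎

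**Corollary 4.4.** *The manifold $R$ is diffeomorphic to a bounded domain of holomorphy in $\mathbb C^2$. If $X$ is a closed, simply connected complex surface, the embedding in Theorem 4.1 can be chosen so that its image is a Stein open subset of $X$.*

*Proof.* By [G2, Theorem 1.1], an open subset of a complex surface is smoothly isotopic to a Stein open subset if its induced almost-complex structure is homotopic to a Stein structure. This condition holds for every embedded copy of $R$, since $R$ is contractible and Stein. Apply it first to an embedding of $R$ in the open unit ball of $\mathbb C^2$, which exists by Theorem 4.1 with $X=B^4$. Then apply it to $R\subset X$. An isotopy of $R$ is ambient on each compact subset, so it preserves the diffeomorphism type of every $X_f$. ∎

**Remarks.** (a) The manifold $R$ is exotic. Its regluings in the $K3$ surface change the Seiberg–Witten invariants, which is impossible for the standard $\mathbb R^4$ [G4, §2]. It is not the universal $\mathbb R^4$ of Freedman and Taylor, all of whose end diffeomorphisms extend [G4].

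(b) Noncompactness is essential in Theorem 4.1. When $X$ is the $K3$ surface, the image of $R$ lies in no compact contractible submanifold. Otherwise, a fixed collection of surfaces of positive square spanning $H_2(X;\mathbb Q)$ would survive in every $X_f$. The adjunction inequality would then bound the divisibilities of their basic classes, whereas these are unbounded among the knot surgeries of [FS]. This is the obstruction to compact corks discussed in [MS] and [Y].

(c) Our proof uses the infinitely many commuting maps $f_i$. We do not know whether a finitely generated group of end diffeomorphisms can produce all smoothings of the $K3$ surface.
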